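\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.3cm,right=2.3cm,top=3cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\T}{\mathbb T^2}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bb}{\mathbf b}
\newcommand{\be}{\mathbf e}
\newcommand{\bS}{\mathbf S}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bD}{\mathbf D}
\newcommand{\bI}{\mathbf I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\tU}{\widetilde U}
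\newcommand{\tW}{\widetilde W}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title[Stable blow-up in a quasi-incompressible diffuse interface model]{Quasi-Incompressible Diffuse Interface Model for Two-Phase Flows with Different Densities: Stable Self-Similar Blow-Up}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Navier--Stokes/Cahn--Hilliard system of Lowengrub and Truskinovsky is studied on the two-dimensional torus, with the logarithmic potential and without external forces. For any two distinct densities it is shown that an \emph{open} set of smooth, strictly separated initial data leads to a singularity in finite time, at which a pure phase is reached. This set is dense in the energy space. The singularity is asymptotically self-similar. Its profile belongs to an explicit one-parameter family, and the blow-up exponent depends on the data. In the proof the equations are pulled back to a fixed disc and linearized at the profile. The rest of the flow is controlled by an $L^2$-estimate for the velocity together with pointwise estimates for the phase field along the flow map.
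\end{abstract}

\section{Introduction}

Diffuse interface models replace the boundary between two immiscible fluids by a thin mixing layer. For equal densities the standard choice is model H \cite{HH}. For different densities two thermodynamically consistent extensions are in common use, see \cite{EZAS} for a comparison. The one by Abels, Garcke and Gr\"un \cite{AGG} is based on the volume-averaged velocity, which is divergence free. The one by Lowengrub and Truskinovsky \cite{LT} is based on the mass-averaged velocity. The aim of this work is to show that in two dimensions the second model forms singularities in a stable way, and to describe them. The model reads
\begin{equation}\label{LT}
\begin{cases}
\partial_t\rho+\dv(\rho\bv)=0,\\
\rho D_t\bv-\dv\bS+\nabla p=-\dv(\rho k(c)\nabla c\otimes\nabla c),\\
\rho D_tc=\dv(m(c)\nabla\mu),\\
\mu=\beta p+\Psi'(c)+\frac12k'(c)|\nabla c|^2-\rho^{-1}\dv(\rho k(c)\nabla c),
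\end{cases}
\end{equation}
where $D_t=\partial_t+\bv\cdot\nabla$ and $\bS=\nu(c)(\nabla\bv+\nabla\bv^T)+\eta(c)\dv\bv\,\bI$. The unknowns are the velocity $\bv$, the pressure $p$, the difference $c\in[-1,1]$ of the mass fractions and the chemical potential $\mu$. The specific volume is $1/\rho=V(c)=V_0+\beta c$, so $\beta\neq0$ means that the densities differ. Moreover, $m$ is the mobility, $k$ is the capillary coefficient, which is constant in \cite{LT}, and $\Psi$ is the logarithmic (Flory--Huggins) potential. We pose \eqref{LT} on $\T=\mathbb R^2/2\pi\mathbb Z^2$.

For the model of \cite{AGG} with constant mobility the two-dimensional theory is complete. Strong solutions are global and stay strictly separated from the pure phases $\pm1$, see Giorgini \cite{Gi} and Abels, Garcke and Giorgini \cite{AGGi}. Abels, Garcke and Poiatti \cite{AGP1,AGP2} extended this to evolving surfaces.

Much less is known for \eqref{LT}, because the pressure enters the chemical potential. Abels constructed weak solutions for a modified free energy \cite{A09} and proved short time strong well-posedness \cite{A12}. For the variant written in volume fractions, Fei, Fei, Han and Liu obtained local strong solutions \cite{FFHL1} and, with a fractional gradient energy, weak solutions \cite{FFHL2}. In the latter paper the logarithmic potential is singled out as an open case. Abels, Garcke and Wittmann \cite{AGW} treated this potential in a quasi-stationary version with phase transitions. Recently Fei, Fei, Liu and Wu \cite{FFLW} constructed global weak solutions for a class of singular free energies without spatial regularization. For the related Navier--Stokes--Korteweg system with special density dependent coefficients, both large global solutions \cite{HLZ} and implosions \cite{HG} are known. An implosion cannot occur in \eqref{LT}, where the density is confined to a compact interval.

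This leaves the question whether the two-dimensional theory of \cite{Gi,AGGi} has a counterpart for \eqref{LT}, if not for all smooth data then at least for generic ones. We know of no published answer. Theorem \ref{main} shows that even the generic statement is false. If $c$ has a nondegenerate maximum close to the pure lighter phase, and the flow expands fast enough at that point, then this phase is reached at a finite time $T$, with
\[
1-\max c(t)\sim a_\infty(T-t)^{1/(1-\kappa_\infty)} .
\]
Here $a_\infty>0$ and $\kappa_\infty>0$ depend on the data. No symmetry is assumed, and the conditions on the data are open.

Our short time theory follows the contraction argument of \cite{AGP1}, see also Abels and Weber \cite{AW}. There a problem on a moving domain is pulled back to a fixed one by a map adapted to the divergence constraint, and then linearized. The velocity is treated in $L^2$, and the phase field in a stronger norm which gives pointwise control. In \cite{AGP1} this keeps the solution away from the pure phases for a short time. Our blow-up analysis has a similar outline, but follows a solution into a pure phase. Our moving domain is a disc which travels with the maximum of $c$ and shrinks to a point. On it, a quantity $u$ comparable to $1-c$ solves, to leading order,
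\begin{equation}\label{toda}
\partial_t^2u=\Theta\,\Delta\ln u,\qquad\Theta>0 .
\end{equation}
In geometry this is known as the Boyer--Finley equation \cite{BF} and as the hyperbolic geometric flow \cite{KLX}. It has an explicit one-parameter family of smooth self-similar solutions. Solutions of this kind can be produced by the methods of Ward \cite{Wa} and Tod \cite{To}, and we claim no novelty for the formula.

The main difficulty is that the linearization at these profiles has two neutral and two weakly damped modes, while viscosity and capillarity are only barely subcritical. We control the parameter of the profile through the ratio $\sqrt{\det\nabla^2u}/(\dv\bv)^2$ at the minimum of $u$, which turns out to be almost conserved. The use of modulation parameters fixed by a Taylor jet, and of the damping of high derivatives in self-similar variables, follows Buckmaster, Shkoller and Vicol \cite{BSV} and Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}.

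The paper is arranged as follows. In Section \ref{sec:model} we eliminate the pressure, and Section \ref{sec:setting} collects the tools. The main result is stated in Section \ref{sec:main}, and Section \ref{sec:local} contains the short time theory. The pullback equations are derived in Section \ref{sec:pull} and estimated in Section \ref{sec:est}, which is the core of the paper. Section \ref{sec:proof} concludes the proof. Two appendices treat the linearized problem and the profiles.

\section{Reformulation of the model}\label{sec:model}

The assumptions on the coefficients are listed in Section \ref{sec:main}. Replacing $c$ by $-c$ if necessary, we take $\beta>0$, so that $c=1$ is the lighter fluid. We set
\[
u:=\ln\frac{V(1)}{V(c)}\in[0,u_+],\qquad u_+:=\ln\frac{V(1)}{V(-1)},\qquad \pi:=\frac\mu\beta,
\]
and regard functions of $c$ as functions of $u$. Then $\rho=e^u/V(1)$ and $dc/du=-V/\beta$. The first equation in \eqref{LT} becomes $D_tu+\dv\bv=0$, that is, $\beta\rho D_tc=\dv\bv$. Given this, the third one is equivalent to $\dv(\beta^2m\nabla\pi)=\dv\bv$. We normalize $\pi$ to have mean zero.

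Let $\phi=\phi(u)$ satisfy $\phi'=\sqrt{\rho k}\,V/\beta$, so that $\nabla\phi=-\sqrt{\rho k}\,\nabla c$. The last equation in \eqref{LT} then gives
\begin{equation}\label{pressure}
p=\pi-\beta^{-1}\Psi'(c)-\phi'\Delta\phi-\tfrac12|\nabla\phi|^2 .
\end{equation}
Since $\nabla\rho=\rho\nabla u$, it follows that
\[
\nabla p+\dv(\nabla\phi\otimes\nabla\phi)=\nabla\pi-\beta^{-1}\nabla\Psi'(c)-\rho\nabla(\rho^{-1}\phi'\Delta\phi).
\]
If $\theta(1-c)\ln(1-c)$ is the part of $\Psi$ which is singular at $c=1$, then $\Psi'(c)+\theta\ln u$ is smooth on $[0,u_+)$. Hence \eqref{LT} is equivalent to
\begin{equation}\label{red}
\begin{cases}
D_tu+\dv\bv=0,\\
D_t\bv-\rho^{-1}\dv\bS-\nabla(K\Delta u)+\Theta\nabla\ln u=\nabla(K_1|\nabla u|^2-G)-\rho^{-1}\nabla\pi,\\
\dv(\beta^2m\nabla\pi)=\dv\bv .
\end{cases}
\end{equation}
Here $\Theta=\theta V(1)/\beta$, the functions $K=\phi'^2/\rho>0$ and $K_1=\phi'\phi''/\rho$ are smooth on $[0,u_+]$, and $G$ is smooth on $[0,u_+)$.

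Let $h:=\dv\bv$ and $\bar\nu:=(2\nu+\eta)/\rho$. Taking the divergence of the second equation, we find
\begin{equation}\label{heq}
D_tu=-h,\qquad D_th=-\Theta\Delta\ln u+\bar\nu\Delta h+K\Delta^2u+\mathcal R,\qquad\mathcal R=\dv\mathbf r_1+r_0 .
\end{equation}
The terms $\mathbf r_1$ and $r_0$ are polynomials in $\nabla u$, $\nabla\pi$, $\nabla\bv$ and $\nabla^2u$, with coefficients smooth in $u\in[0,u_+)$. Their degree in $(\nabla\bv,\nabla^2u)$ is at most two.

\section{Flow map and functional setting}\label{sec:setting}

We write $\norm\cdot$ and $\norm\cdot_\infty$ for the norms of $L^2$ and $L^\infty$, and $[\,\cdot\,]$ for the H\"older seminorm with exponent $1/10$. Furthermore, $f^\alpha:=\partial^\alpha f$ for a multi-index $\alpha$, $\langle y\rangle:=1+|y|$, and $B_1$ is the closed unit disc. Norms of smooth functions are locally Lipschitz in time, and differential inequalities for them are meant almost everywhere.

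\subsection{Flow map and Piola identity}
Let $X(t,\cdot)$ be the flow of $\bv$ and $J=\det\nabla X$. The Piola transform $\widetilde\bv=J(\nabla X)^{-1}\bv\circ X$ satisfies $\dv\widetilde\bv=J\,h\circ X=\partial_tJ$. Therefore $u\circ X=u(0)-\ln J$. This is the reason for our choice of $u$: after the pullback, the phase field is determined by the Jacobian. If $D_tg=F$, then $\partial_t(g\circ X)=F\circ X$. Comparing two trajectories for the last inequality, we obtain
\begin{equation}\label{transport}
\frac d{dt}\int\rho g=\int\rho F,\qquad\frac d{dt}\norm g_\infty\le\norm F_\infty,\qquad\frac d{dt}[g]\le\norm{\nabla\bv}_\infty[g]+[F].
\end{equation}

\subsection{Function spaces and inequalities}
We use the Moser inequalities on $\T$, see \cite[Ch.~13, \S3]{Ta}. For $|\alpha|+|\alpha'|\le n$ and smooth $F$,
\begin{equation}\label{moser}
\begin{gathered}
\norm{f^\alpha g^{\alpha'}}\le C(\norm f_\infty\norm g_{H^n}+\norm g_\infty\norm f_{H^n}),\qquad\norm{F(f)}_{H^n}\le C(\norm f_\infty)(1+\norm f_{H^n}),\\
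\norm{\partial^\alpha(fg)-fg^\alpha}\le C(\norm{\nabla f}_\infty\norm g_{H^{n-1}}+\norm g_\infty\norm f_{H^n}).
\end{gathered}
\end{equation}
We also use Agmon's inequality $\norm f_\infty^2\le C\norm f\norm f_{H^2}$. If $D$ is the unit disc or a square with side length in $[1,2]$, then
\begin{equation}\label{interp}
\norm f_{C^{n-2}(D)}+\norm f_{H^n(D)}\le C(\norm f_{L^\infty(D)}+\norm{\nabla^nf}_{L^2(D)}).
\end{equation}
To bound derivatives of $f$ only, we may subtract a constant and replace $\norm f_{L^\infty(D)}$ by $[f]$. Finally, for a solution of \eqref{red} we put
\[
X_s:=1+\norm u_{H^{s+1}}+\norm\bv_{H^s},\qquad\Lambda:=1+\norm u_{C^2}+\norm\bv_{C^1}.
\]

\section{Assumptions and main result}\label{sec:main}

Throughout the paper the coefficients are subject to the following conditions.
\begin{enumerate}[label=$(L_{\arabic*})$]
\item\label{L1} $V(c)=V_0+\beta c$ with $V_0>\beta>0$.
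\item\label{L2} $k,m,\nu,\eta\in C^\infty([-1,1])$, with $k,m,\nu>0$ and $\nu+\eta\ge0$.
\item\label{L3} $\Psi(c)=\theta(1-c)\ln(1-c)+\widetilde\theta(1+c)\ln(1+c)+\Psi_0(c)$, with $\theta,\widetilde\theta>0$ and $\Psi_0\in C^\infty([-1,1])$.
\end{enumerate}
A smooth pair $(c_*,\bv_*)$ on $\T$ is called a \emph{contact state} if $c_*(0)=1$, $|c_*|<1$ elsewhere, $\nabla^2c_*(0)$ is negative definite, and $A_*:=\dv\bv_*(0)>0$. To such a state we associate the number
\[
\kappa_*:=2\theta A_*^{-2}\sqrt{\det\nabla^2c_*(0)}.
\]
For $0\le\kappa<\frac12$, the \emph{profile} $U_\kappa:\mathbb R^2\to[1,\infty)$ is defined by
\begin{equation}\label{profile}
U_\kappa^{1-\kappa}-(1-\kappa)|y|^2U_\kappa^\kappa=1 .
\end{equation}
Smooth data with $|c_0|<1$ generate a unique maximal smooth solution with $|c|<1$, see Proposition \ref{local}.

\begin{theorem}[Stable self-similar blow-up]\label{main}
Assume \ref{L1}--\ref{L3} and let $(c_*,\bv_*)$ be a contact state. There is $\eps_*>0$, depending only on the coefficients and on the ratio of the eigenvalues of $\nabla^2c_*(0)$, with the following property. If
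\begin{equation}\label{small}
|\Delta c_*(0)|\,(A_*^{-1}+A_*^{-2})\le\eps_*,
\end{equation}
then there is $\delta>0$ such that, for all smooth $(c_0,\bv_0)$ with
\begin{equation}\label{data}
|c_0|<1,\qquad\norm{c_0-c_*}_{H^{11}}+\norm{\bv_0-\bv_*}_{H^{10}}<\delta,
\end{equation}
the maximal smooth solution of \eqref{LT} has a finite life span $T$.

Moreover, there are $\kappa_\infty\in[\kappa_*/2,2\kappa_*]$, constants $a_\infty,L_\infty>0$ and a curve $\xi(t)$ of maximum points of $c(t)$ such that, as $t\to T$,
\begin{equation}\label{asym}
\frac{1-c\big(t,\,\xi(t)+L_\infty(T-t)^{\frac{1-2\kappa_\infty}{2-2\kappa_\infty}}\,y\big)}{a_\infty(T-t)^{\frac1{1-\kappa_\infty}}}\longrightarrow U_{\kappa_\infty}(y)\quad\text{in }C^4(\{|y|\le\tfrac12\}).
\end{equation}
Both $\norm{\nabla p(t)}_\infty$ and $\norm{\nabla^2\bv(t)}_\infty$ tend to infinity as $t\to T$.
\end{theorem}

\begin{corollary}\label{dense}
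Among the smooth data with $|c_0|<1$ there is a set, open with respect to $H^{11}\times H^{10}$, all of whose solutions blow up in the manner of Theorem \ref{main}. It is dense in the energy space $\{(c,\bv)\in H^1\times L^2:|c|\le1\}$.
\end{corollary}

\begin{remark}
For a given $c_*$, condition \eqref{small} holds whenever $\dv\bv_*(0)$ is large enough. Letting $A_*\to\infty$, we see that $\kappa_\infty$ takes arbitrarily small positive values, so there is no universal blow-up rate. The limiting profile is radial even if $\nabla^2c_*(0)$ is strongly anisotropic.
\end{remark}

\begin{remark}
Only the form \eqref{red} of the equations is used. The volume fraction model of \cite{FFHL1}, with the Flory--Huggins potential and without gravity, takes the same form and is therefore covered.
\end{remark}

\begin{remark}
Solutions independent of a third variable give singular solutions on $\mathbb T^3$, but we make no claim about their stability under three-dimensional perturbations. We do not treat mobilities which vanish at $c=1$, nor the continuation as a weak solution beyond $T$.
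\end{remark}

\section{Short time existence of a regular solution}\label{sec:local}

Let $\nu_*=\min\nu$. The trace-free symmetric part of $\nabla\bw$ has squared $L^2(\T)$-norm $\frac12\norm{\nabla\bw}^2$. Hence \ref{L2} gives the Korn inequality
\begin{equation}\label{korn}
\int\bS(u,\nabla\bw):\nabla\bw\ge\nu_*\norm{\nabla\bw}^2 .
\end{equation}

\begin{lemma}\label{energy}
Let $(u,\bv)$ be a smooth solution of \eqref{red} with $0<u\le u_1<u_+$ and $\norm u_{C^1}+\norm\bv_{C^{1/2}}\le R_1$. For $n\ge1$ there is $C'=C'(n,u_1,R_1)$ such that $\norm{\nabla\pi}_\infty\le C'$, $\norm{\nabla\pi}_{H^n}\le C'X_n$ and, for $|\alpha|\le n$,
\begin{equation}\label{enalpha}
\frac12\frac d{dt}\int\rho\big(|\bv^\alpha|^2+K|\nabla u^\alpha|^2\big)+\nu_*\norm{\nabla\bv^\alpha}^2+\Theta\int\rho\bv^\alpha\cdot\nabla\partial^\alpha\ln u\le C'\Lambda X_n(X_n+\norm\bv_{H^{n+1}}).
\end{equation}
In particular, $E_n^2:=1+\sum_{|\alpha|\le n}\int\rho(|\bv^\alpha|^2+K|\nabla u^\alpha|^2)$ satisfies
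\begin{equation}\label{enn}
\frac d{dt}E_n\le C'\Lambda^2E_n+C_n\norm{\nabla\ln u}_{H^n},
\end{equation}
where $C_n$ depends only on $n$ and the coefficients.
\end{lemma}

\begin{proof}
The Schauder estimate for equations in divergence form \cite[Thm.~8.32]{GT} bounds $\norm{\nabla\pi}_\infty$. Applying $\partial^\alpha$ to the third equation and testing with $\pi^\alpha$, we obtain the $H^n$-bound from \eqref{moser} by induction on $|\alpha|$.

Now we apply $\partial^\alpha$ to the second equation and test with $\rho\bv^\alpha$. We write $\simeq$ for equality up to terms bounded by the right-hand side of \eqref{enalpha}. By \eqref{transport} and \eqref{moser},
\[
\int\rho\bv^\alpha\cdot\partial^\alpha D_t\bv\simeq\frac12\frac d{dt}\int\rho|\bv^\alpha|^2,\qquad\int\rho\bv^\alpha\cdot\partial^\alpha(\rho^{-1}\nabla\pi)\simeq0 .
\]
We write $\rho^{-1}\dv\bS=\dv(\rho^{-1}\bS)-\bS\nabla\rho^{-1}$. Since $\partial^\alpha(\rho^{-1}\bS)-\rho^{-1}\bS(u,\nabla\bv^\alpha)$ is bounded in $L^2$ by $C'\Lambda X_n$, the viscous term is $\simeq\int\bS(u,\nabla\bv^\alpha):\nabla\bv^\alpha$, and \eqref{korn} applies.

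Likewise, $\partial^\alpha(K\Delta u+K_1|\nabla u|^2-G)-K\Delta u^\alpha$ is bounded in $L^2$ by $C'\Lambda X_n$. So the remaining terms, apart from the logarithm, are
\[
\simeq\int\dv(\rho\bv^\alpha)K\Delta u^\alpha\simeq-\int\rho K\,\nabla\dv\bv^\alpha\cdot\nabla u^\alpha\simeq\int\rho K\,D_t\nabla u^\alpha\cdot\nabla u^\alpha\simeq\frac12\frac d{dt}\int\rho K|\nabla u^\alpha|^2 .
\]
In the third step we applied $\nabla\partial^\alpha$ to the first equation. The commutator is bounded by $C'(\Lambda X_n+\norm\bv_{H^{n+1}})$. This proves \eqref{enalpha}. Summing over $\alpha$ and using Young's inequality gives \eqref{enn}.
\end{proof}

\begin{proposition}\label{local}
For smooth $(u_0,\bv_0)$ with $0<u_0<u_+$, system \eqref{red} has a unique maximal smooth solution with $0<u<u_+$, defined on an interval $[0,T)$. If $T<\infty$, then $\Lambda+\norm{1/u}_\infty+\norm{1/(u_+-u)}_\infty$ is unbounded on $[0,T)$.
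\end{proposition}

\begin{proof}
We follow the scheme of \cite{AW,AGP1}. Fix $n\ge3$ and $T_0\le1$. With all time integrals over $(0,T_0)$, let
\[
\mathbb X^j=(L^2H^{j+2}\cap H^1H^j)\times(L^2H^{j+1}\cap H^1H^{j-1}),\qquad\mathbb Y^j=L^2H^j\times L^2H^{j-1}.
\]
We include the $H^{j+1}\times H^j$-norm of the initial value in the norm of $\mathbb X^j$. Then $\mathbb X^j$ embeds in $C([0,T_0];H^{j+1}\times H^j)$ uniformly in $T_0$. With $\rho_0=\rho(u_0)$ and $K_0=K(u_0)$, we write \eqref{red} as $\mathcal L(u,\bv)=\mathcal N(u,\bv)$, where
\begin{equation}\label{lin}
\mathcal L(w,\bw):=\big(\partial_tw+\dv\bw,\ \ \partial_t\bw-\dv(\rho_0^{-1}\bS(u_0,\nabla\bw))-\nabla(K_0\Delta w)\big).
\end{equation}
By Lemma \ref{maxreg}, the initial value problem for $\mathcal L$ has maximal regularity from $\mathbb Y^n$ to $\mathbb X^n$.

On a ball of $\mathbb X^n$ with the given initial value we have $\norm{u-u_0}_{L^\infty H^n}\le CT_0^{1/2}$, and the analogous bound holds for differences. For small $T_0$, the values of $u$ thus stay in a compact subset of $(0,u_+)$. The terms of highest order in $\mathcal N$ are
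\[
\dv\big(\rho^{-1}\bS(u,\nabla\bv)-\rho_0^{-1}\bS(u_0,\nabla\bv)\big)+\nabla\big((K-K_0)\Delta u\big).
\]
Since $H^n$ is an algebra, they have Lipschitz constant $CT_0^{1/2}$. All other terms, including the one with $\pi$, are locally Lipschitz from $H^{n+1}\times H^n$ to $H^n\times H^{n-1}$. They gain the factor $T_0^{1/2}$ by integration in time.

The contraction mapping theorem gives a unique solution in $\mathbb X^n$. Its existence time depends only on $X_n(0)$ and on the distance of $u_0$ from $\{0,u_+\}$. The proof of Lemma \ref{energy} is valid in $\mathbb X^n$, with $H^1$--$H^{-1}$ pairings in place of some integrals. While the quantity in the statement is bounded, we have $\norm{\nabla\ln u}_{H^n}\le CE_n$, and \eqref{enn} bounds $E_n$. Hence the life span does not depend on $n$, and the criterion follows.
\end{proof}

\section{Pullback equations}\label{sec:pull}

Let $(u,\bv)$ be a smooth solution. Let $\xi(t)$ be a smooth curve of nondegenerate local minima of $u(t)$ along which $h>0$. We define
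\begin{equation}\label{param}
\begin{gathered}
a=u(t,\xi),\qquad A=h(t,\xi),\qquad L^2=\frac{4a}{\Delta u(t,\xi)},\\
\sigma=\frac aA,\qquad\kappa=\frac{4\Theta a}{A^2L^2},\qquad\eps=\frac\sigma{L^2}=\frac{\kappa A}{4\Theta}.
\end{gathered}
\end{equation}
Since $da/dt=-A$, the new time $\tau=\ln(a(0)/a)$ satisfies $dt=\sigma\,d\tau$. From now on a prime denotes $d/d\tau$. We put
\[
\gamma=-\frac{L'}L,\qquad\omega=-\frac{A'}A,\qquad\zeta=\frac\sigma L\Big(\frac{d\xi}{dt}-\bv(t,\xi)\Big),
\]
and we pull back by $x=\xi+Ly$:
\[
U(\tau,y)=\frac{u(t,x)}a,\qquad W(\tau,y)=\frac{h(t,x)}A .
\]
These functions live on the torus $L^{-1}\T$, on which $|y|$ denotes the distance to the origin. Their derivatives and norms always refer to $y$. By construction,
\[
U(0)=W(0)=1,\qquad\nabla U(0)=0,\qquad\nabla^2U(0)=2\bM,\qquad\bM=\bI+\bQ,\quad\tr\bQ=0 .
\]
We write $\bQ^2=q^2\bI$ with $0\le q<1$, and $\nabla^2W(0)=2\bN$. On $B_1$ the equations \eqref{heq} become
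\begin{equation}\label{pull}
\begin{cases}
\partial_\tau U+\bb\cdot\nabla U=U-W+f_1,\\
\partial_\tau W+\bb\cdot\nabla W=\omega W-\frac\kappa4\Delta\ln U+f_2,
\end{cases}\qquad\bb:=\gamma y-\zeta,
\end{equation}
where $f_1=-\be\cdot\nabla U$, $f_2=F-\be\cdot\nabla W$, and
\[
\be=\frac\sigma L\big(\bv(t,x)-\bv(t,\xi)\big),\qquad F=\eps\bar\nu\Delta W+\eps^2K\Delta^2U+\frac{\kappa L^2}{4\Theta}\mathcal R .
\]
Note that $f_1$ and $\nabla f_1$ vanish at the origin. Evaluating \eqref{pull} and its derivatives at $y=0$, we obtain
\begin{gather}
2\bM\zeta=\nabla W(0),\qquad\omega=\kappa-\zeta\cdot\nabla W(0)-f_2(0),\qquad\kappa'/\kappa=2\omega+2\gamma-1,\label{mod1}\\
\bM'=(1-2\gamma)\bM-\bN+\tfrac12(\zeta\cdot\nabla)\nabla^2U(0)+\tfrac12\nabla^2f_1(0),\label{mod2}\\
\bN'=(\omega-2\gamma)\bN+\kappa(\bM+\bM^2)-\tfrac\kappa8\nabla^2\Delta U(0)+\tfrac12(\zeta\cdot\nabla)\nabla^2W(0)+\tfrac12\nabla^2f_2(0).\label{mod3}
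\end{gather}
The last identity in \eqref{mod1} is the logarithmic derivative of the definition of $\kappa$. For \eqref{mod3} we used that the quartic Taylor term of $\ln U$ is that of $U$ minus $\frac12(y\cdot\bM y)^2$, and that $\frac12\Delta(y\cdot\bM y)^2=4y\cdot(\bM+\bM^2)y$. Since $\tr\bM=2$, the trace of \eqref{mod2} determines $\gamma$.

\begin{lemma}\label{prof}
Let $W_\kappa:=U_\kappa-(\frac12-\kappa)y\cdot\nabla U_\kappa$. The pair $(U_\kappa,W_\kappa)$ is smooth in $(\kappa,y)$ and equals $(1+|y|^2,1)$ for $\kappa=0$. It is a stationary solution of \eqref{pull} with $\gamma=\frac12-\kappa$, $\omega=\kappa$, $\zeta=0$ and $f_1=f_2=0$. It satisfies the above normalization with $\bM=\bI$ and $\bN=2\kappa\bI$.
\end{lemma}

The verification is given in Appendix \ref{app:prof}.

\section{A priori estimates for the pullback problem}\label{sec:est}

Fix a contact state satisfying \eqref{small} and data satisfying \eqref{data}. Let $u_*$ correspond to $c_*$. Define $q_*\in[0,1)$ by requiring that the eigenvalues of $\nabla^2u_*(0)$ have ratio $(1+q_*)/(1-q_*)$, and set
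\[
q_1=\tfrac12(1+q_*),\qquad u_1=\tfrac12(\max u_*+u_+).
\]
We fix $R\ge400$ with $(1-q_1)R^{1/10}\ge6$.

Constants $C$ depend only on the coefficients and on $q_*$. Constants $C_*$ may also depend on $(c_*,\bv_*)$ and on the number $R_*$ below, but not on $\delta$, on the initial data or on time. We first choose $\eps_*$ small in terms of the constants $C$, and then $\delta$ small in terms of the constants $C_*$. The symbol $o(1)$ denotes quantities which tend to zero as $\delta\to0$, uniformly in the data and in time.

We measure the solution by $\cS:=\cE+\norm{\nabla W}_\infty+[\nabla^2U]$, where
\[
\cE^2:=\frac{L^{16}}{A^2}\sum_{|\alpha|=10}\int_{\T}\rho\Big(|\bv^\alpha|^2+K|\nabla u^\alpha|^2+\Theta\frac{|u^\alpha|^2}u\Big)dx .
\]
For small $\delta$, the function $u_0$ has a nondegenerate global minimum at a point $\xi(0)=o(1)$. Since $\nabla^2u_*(0)=-\beta V(1)^{-1}\nabla^2c_*(0)$, we have at $t=0$
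\begin{equation}\label{init}
a,\ L,\ \cS=o(1),\qquad A=A_*+o(1),\qquad q=q_*+o(1),\qquad\kappa\sqrt{1-q^2}=\kappa_*+o(1).
\end{equation}
Indeed, $a/L^2$ converges to a positive number, and so $\cS(0)\le C_*L(0)^{1/10}$. Moreover,
\begin{equation}\label{initlow}
U(0,y)\ge3|y|^{19/10}\qquad\text{for }|y|\ge R .
\end{equation}
To see this, note that $\nabla^2u_0\ge(1-q_1)aL^{-2}\bI$ on a disc around $\xi(0)$ whose radius does not depend on $\delta$. There $U\ge\frac12(1-q_1)|y|^2$. Outside this disc we have $u_0\ge C_*^{-1}$, while $a|y|^{19/10}\le C_*L^{1/10}$.

In this section we assume that the solution and the curve $\xi$ exist on $[0,t_1]$ and satisfy there:
\begin{enumerate}[label=$(B_{\arabic*})$]
\item\label{B1} $q\le q_1$, \ $\frac12\kappa_*\le\kappa\sqrt{1-q^2}\le2\kappa_*$, \ $0<A\le2A(0)$ \ and \ $L\le2L(0)$;
\item\label{B2} $\cS\le\kappa_*^{3/4}$;
\item\label{B3} $U\ge|y|^{19/10}$ for $|y|\ge R$;
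\item\label{B4} $u\le u_1$ and $X_2\le R_*$.
\end{enumerate}
The number $R_*$ depends only on the contact state and is fixed at the end of Section \ref{sec:p1}. By \eqref{small} and \ref{B1},
\[
C^{-1}\kappa_*\le\kappa\le C\kappa_*,\qquad\kappa_*+\kappa_*A_*+\eps\le C\eps_*,\qquad L=o(1).
\]
The following two propositions improve all of these assumptions. They are proved in Sections \ref{sec:p1} and \ref{sec:p2}.

\begin{proposition}\label{prop1}
On $[0,t_1]$ we have $U\ge1$ and
\begin{gather*}
\cS\le C\kappa_*,\qquad\tfrac12\kappa\le\omega\le2\kappa,\qquad|\gamma-\tfrac12|+|\zeta|\le10^{-3},\\
U\ge2|y|^{19/10}\ \text{ for }|y|\ge R,\qquad u\le\max u_*+o(1),\qquad X_2\le R_*/2 .
\end{gather*}
Furthermore,
\begin{equation}\label{ball}
\begin{gathered}
\norm{\nabla^3U}_{C^5(B_1)}\le C\kappa_*^{1/2},\qquad\norm{\nabla W}_{C^6(B_1)}\le C\kappa_*,\\
\norm{f_1}_{C^6(B_1)}+\norm{f_2}_{C^5(B_1)}\le f:=C\kappa_*\eps+C_*L^{1/2},
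\end{gathered}
\end{equation}
and the function $f$ satisfies $f\le C_*e^{-\kappa_*\tau/C}$ and $\int f\,d\tau\le C\eps_*+o(1)$.
\end{proposition}

\begin{proposition}\label{prop2}
Let $\tU=U-U_{\kappa(\tau)}$ and $\tW=W-W_{\kappa(\tau)}$. On $[0,t_1]$ we have
\[
q\le q_*+C\eps_*+o(1),\qquad\big|\ln\big(\kappa\sqrt{1-q^2}/\kappa_*\big)\big|\le C\eps_*^{1/2}+o(1),
\]
and
\begin{equation}\label{decay}
q+\norm\tU_{H^6(B_1)}+\norm\tW_{H^5(B_1)}+|\omega-\kappa|+|\gamma-\tfrac12+\kappa|+|\kappa'|\le C_*e^{-\kappa_*\tau/C}.
\end{equation}
\end{proposition}

\subsection{Proof of Proposition \ref{prop1}}\label{sec:p1}

\emph{Step 1: the logarithm.} By \ref{B1} and \ref{B2} we have $\nabla^2U\ge(1-q_1)\bI$ for $|y|\le R$. Hence
\begin{equation}\label{near}
U\ge1+\tfrac12(1-q_1)|y|^2\qquad\text{for }|y|\le R .
\end{equation}
Together with \ref{B3} this gives $U\ge1$ and $U\ge C^{-1}\langle y\rangle^{19/10}$ everywhere. From \ref{B2} we also get $|\nabla^2U|\le C\langle y\rangle^{1/10}$, $|\nabla U|\le C\langle y\rangle^{11/10}$ and $|W|\le1+\kappa_*^{3/4}|y|$. Therefore
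\begin{equation}\label{ratios}
\frac{|\nabla U|}U\le C\langle y\rangle^{-4/5},\qquad\frac{|\nabla^2U|}U\le C\langle y\rangle^{-9/5},\qquad\frac{|W|}U\le2,\qquad\frac{|W|}U\le\frac1{100}\ \text{ if }|y|\ge R .
\end{equation}
A change of variables in the definition of $\cE$ shows that
\[
\norm{\nabla^9W}+\eps\norm{\nabla^{11}U}+\kappa_*^{1/2}\norm{U^{-1/2}\nabla^{10}U}\le C\cE .
\]
We tile $L^{-1}\T$ by squares $D$ with side length in $[1,2]$ and apply \eqref{interp} to $\nabla W$ and to $\nabla^2U$. This yields
\begin{gather}
\norm{\nabla W}_{C^6}+\eps\norm{\nabla^3U}_{C^6}\le C\cS,\label{highW}\\
\norm{\nabla^3U}_{C^5(D)}+\norm{\nabla^3U}_{H^7(D)}\le C\Big([\nabla^2U]+\sup_DU^{1/2}\,\norm{U^{-1/2}\nabla^{10}U}_{L^2(D)}\Big).\label{highU}
\end{gather}
In particular, $\norm{\nabla^3U}_{C^5(B_1)}\le C\kappa_*^{-1/2}\cS\le C$.

By \eqref{ratios} we have $\sup_DU\le C\inf_DU$, and the lower bound for $U$ gives $\sum_D\sup_DU^{-2}\le C$. We divide \eqref{highU} by $U$ and sum the squares over $D$. Together with \eqref{ratios} this shows that
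\[
\norm{U^{-1}\nabla^jU}\le C\quad(2\le j\le10),\qquad\norm{U^{-1}\nabla^jU}_\infty\le C\quad(1\le j\le8),\qquad\norm{U^{-2}|\nabla U|^2}\le C .
\]
Every derivative of $\ln U$ is a linear combination of products of factors $U^{\alpha_i}/U$. For $|\alpha|=10$, the function $\Pi_\alpha:=\nabla(\partial^\alpha\ln U-U^\alpha/U)$ contains only products of total order $11$ with at least two factors. At most one factor has order greater than $8$. We estimate a factor of highest order in $L^2$, or two factors if all are of first order, and the others in $L^\infty$. The same argument applies to $\nabla^3\ln U$. Thus
\begin{equation}\label{logs}
\norm{\Pi_\alpha}+\norm{\nabla^3\ln U}+\norm{\nabla^3\ln U}_\infty\le C .
\end{equation}

\emph{Step 2: the source terms.} We have $X_{10}\le C_*(1+AL^{-8}\cE)\le C_*L^{-8}$. Interpolation with \ref{B4} and the Sobolev embedding give
\begin{equation}\label{crude}
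X_s\le C_*L^{2-s}\quad(2\le s\le10),\qquad\norm\bv_{C^j}+\norm u_{C^{j+1}}\le C_*L^{7/8-j}\quad(1\le j\le8).
\end{equation}
In particular, $\Lambda\le C_*L^{-1/8}$. By \ref{B4}, Lemma \ref{energy} applies with $C'=C_*$.

By \eqref{moser} and the structure of $\mathcal R$, we have $\norm{\mathcal R}_{H^j}\le C_*\Lambda^2X_{j+2}\le C_*L^{-j-1/4}$ for $j\le8$. Agmon's inequality then gives $\norm{\mathcal R}_{C^j}\le C_*L^{-j-5/4}$ for $j\le6$. So the last term of $F$ is bounded by $C_*L^{3/4}$, together with its $y$-derivatives up to order $6$. The $y$-derivatives of $\bar\nu(u)$ and $K(u)$ of orders $1$ to $5$ are bounded by $C_*L$. Since $\sigma=\eps L^2$, we also have $\norm\be_{C^6(B_1)}\le C_*L$. With \eqref{highW} we conclude that
\begin{equation}\label{sources}
\norm F_{C^5(L^{-1}\T)}+\norm{f_1}_{C^6(B_1)}+\norm{f_2}_{C^5(B_1)}\le C\eps\cS+C_*L^{1/2}.
\end{equation}
Inserting this into \eqref{mod1} and into the trace of \eqref{mod2}, we find
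\begin{equation}\label{modsmall}
|\gamma-\tfrac12|+|\omega|+|\zeta|+\sigma\Lambda^2\le C\kappa_*^{3/4}+o(1)\le10^{-3}.
\end{equation}
Hence $L$ decreases exponentially in $\tau$. Since $\omega\le\gamma/10$, we also have $A\ge C_*^{-1}L^{1/10}$.

\emph{Step 3: the highest derivatives.} Let $|\alpha|=10$. The first equation in \eqref{red} gives
\[
\dv(\rho\bv^\alpha)=-\rho(D_tu^\alpha+\mathcal C_\alpha),\qquad\mathcal C_\alpha=\sum_{0<\alpha'<\alpha}\binom\alpha{\alpha'}\bv^{\alpha'}\cdot\nabla u^{\alpha-\alpha'}.
\]
Applying \eqref{moser} to $\nabla\bv$ and $\nabla^2u$, we get $\norm{\mathcal C_\alpha}\le C\Lambda X_9\le C_*L^{-57/8}$. An integration by parts and \eqref{transport} yield
\[
\int\rho\bv^\alpha\cdot\nabla\frac{u^\alpha}u=\frac12\frac d{dt}\int\rho\frac{|u^\alpha|^2}u-\frac12\int\rho\,\frac hu\,\frac{|u^\alpha|^2}u+\int\rho\,\mathcal C_\alpha\frac{u^\alpha}u .
\]
Here $\sigma|h|/u=|W|/U\le2$ and $u\ge a$. The rest of $\nabla\partial^\alpha\ln u$ equals $L^{-11}\Pi_\alpha$, and its $L^2(\T)$-norm is at most $CL^{-10}$ by \eqref{logs}.

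We insert this into \eqref{enalpha}, sum over $|\alpha|=10$, and absorb the eleventh derivatives of $\bv$ in the dissipation. Multiplying by $\sigma L^{16}/A^2$ and using $\Theta\sigma/(AL^2)=\kappa/4$, we obtain
\[
\tfrac12(\cE^2)'\le(\omega-8\gamma+1)\cE^2+C\kappa\cE+C_*\frac{\sigma L^{7/8}}{A\sqrt a}\cE+C_*\sigma\Lambda^2\Big(\cE^2+\frac{L^{16}}{A^2}\Big).
\]
Now $\sigma/\sqrt a=\sqrt a/A$, $a\le C_*L^2$ and $A\ge C_*^{-1}L^{1/10}$. So the last two terms are at most $C_*L$, which is less than $\kappa_*^2$. By \eqref{modsmall} we get $(\cE^2)'\le-2\cE^2+C\kappa_*^2$. With \eqref{init} this gives $\cE\le C\kappa_*$.

\emph{Step 4: the pointwise norms.} We have $\norm{\nabla W}_\infty=LA^{-1}\norm{\nabla h}_\infty$ and $D_t\nabla h=\nabla D_th-\nabla\bv^T\nabla h$. So \eqref{transport}, \eqref{logs} and \eqref{sources} give
\[
\norm{\nabla W}_\infty'\le(\omega-\gamma+\sigma\Lambda)\norm{\nabla W}_\infty+\tfrac\kappa4\norm{\nabla\Delta\ln U}_\infty+\norm{\nabla F}_\infty\le-\tfrac13\norm{\nabla W}_\infty+C\kappa_*+C\eps\cS .
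\]
Next, $[\nabla^2U]=a^{-1}L^{21/10}[\nabla^2u]$ and $D_t\nabla^2u=-\nabla^2h-\mathcal C$. Here $\mathcal C$ consists of products of the types $\nabla^2\bv\,\nabla u$ and $\nabla\bv\,\nabla^2u$. By \eqref{crude}, $\norm{\mathcal C}_{C^j}\le C_*L^{-j-5/4}$ for $j=0,1$. After rescaling, this term contributes at most $C_*L^{3/4}/A=o(1)$. Moreover, \eqref{interp} and Step 3 give $[\nabla^2W]\le C(\norm{\nabla W}_\infty+\kappa_*)$. Therefore
\[
[\nabla^2U]'\le(1-\tfrac{21}{10}\gamma+\sigma\Lambda)[\nabla^2U]+[\nabla^2W]+o(1)\le-\tfrac1{25}[\nabla^2U]+C\norm{\nabla W}_\infty+C\kappa_* .
\]
Integrating both inequalities, we find $\sup\cS\le C\kappa_*+C\eps_*\sup\cS$, and hence $\cS\le C\kappa_*$.

Now \eqref{ball} follows from \eqref{highW}, \eqref{highU} and \eqref{sources}. By \eqref{mod1}, we have $|\omega-\kappa|\le C\kappa_*^2+f\le\kappa/2$. Thus $A$ and $\eps$ decay like $e^{-\kappa_*\tau/C}$, and
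\begin{equation}\label{inteps}
\int\eps\,d\tau\le\frac1{2\Theta}\int\omega A\,d\tau\le CA_* .
\end{equation}
Since $\kappa_*A_*\le C\eps_*$, the assertions about $f$ follow.

\emph{Step 5: the lower bound.} Consider a trajectory of $\bv$ while it lies in the region $|y|\ge R$. Along it, $(\ln U)'=1-W/U$ and $(\ln|y|)'\le\gamma+|\zeta|/R+\sigma\Lambda$. By \eqref{ratios} and \eqref{modsmall},
\[
\big(\ln(U|y|^{-19/10})\big)'\ge0.99-1.9\cdot0.503>0 .
\]
Followed backwards, the trajectory reaches either $\tau=0$ or the circle $|y|=R$. In both cases $U|y|^{-19/10}\ge3$ there, by \eqref{initlow} and \eqref{near}. This proves the lower bound.

\emph{Step 6: the bounds in \ref{B4}.} We have $\int\Lambda^2dt\le C_*\int\eps L^{7/4}d\tau=o(1)$. Since $D_tu=-h$, this gives $u\le\max u_*+o(1)$. By Poincar\'e's inequality and \eqref{logs}, $\norm{\nabla\ln u}_{H^2}\le CL^{-2}$. Also $\int L^{-2}dt=\int\eps\,d\tau$. Hence \eqref{enn} with $n=2$ and \eqref{inteps} yield
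\[
X_2\le C\big(1+\norm{u_*}_{H^3}+\norm{\bv_*}_{H^2}+A_*\big).
\]
The constant $C$ does not depend on $R_*$, and we define $R_*$ as twice the right-hand side. \qed

\subsection{Proof of Proposition \ref{prop2}}\label{sec:p2}

In this proof all norms are taken on $B_1$. We have $\tW(0)=\tU(0)=0$, $\nabla\tU(0)=0$ and $\nabla^2\tU(0)=2\bQ$. Let
\[
e^2:=\sum_{|\alpha|=5}\int_{B_1}\Big(|\tW^\alpha|^2+\frac\kappa{4U}|\nabla\tU^\alpha|^2\Big)dy,\qquad z:=\norm{\nabla\tW}_\infty+\kappa_*^{1/2}\norm{\nabla^3\tU}_\infty+e .
\]
By \eqref{ball} and Lemma \ref{prof} we have $z\le C\kappa_*$. By \eqref{interp},
\begin{equation}\label{znorm}
\norm\tW_{H^5}+\kappa_*^{1/2}\norm{\nabla^3\tU}_{H^3}\le Cz,\qquad\norm\tU_{H^6}\le C(q+\kappa_*^{-1/2}z).
\end{equation}
Since $\nabla W(0)=\nabla\tW(0)$ and $\bN=2\kappa\bI+O(z)$, the relations \eqref{mod1}, \eqref{mod2} and \eqref{ball} give
\begin{equation}\label{modz}
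|\zeta|\le Cz,\qquad|\omega-\kappa|\le C(\kappa_*z+f),\qquad1-2\gamma=\tfrac12\tr\bN+O(\kappa_*^{1/2}z+f).
\end{equation}
In particular,
\begin{equation}\label{modz2}
|\gamma-\tfrac12+\kappa|+|\kappa'|/\kappa\le C(z+f).
\end{equation}

\emph{Step 1: the fast modes.} Subtracting the equations of the profile from \eqref{pull}, we get
\begin{equation}\label{diff}
\begin{cases}
\partial_\tau\tU+\bb\cdot\nabla\tU=\tU-\tW+g_1,\\
\partial_\tau\tW+\bb\cdot\nabla\tW=\omega\tW-\frac\kappa4\Delta(\ln U-\ln U_\kappa)+g_2 .
\end{cases}
\end{equation}
With $\widetilde\bb=(\gamma-\frac12+\kappa)y-\zeta$, the sources are
\[
g_1=f_1-\widetilde\bb\cdot\nabla U_\kappa-\kappa'\partial_\kappa U_\kappa,\qquad g_2=f_2+(\omega-\kappa)W_\kappa-\widetilde\bb\cdot\nabla W_\kappa-\kappa'\partial_\kappa W_\kappa .
\]
All derivatives of $W_\kappa$ in $y$ are $O(\kappa)$ on $B_1$. Hence
\[
\norm{g_1}_{C^6}\le C(z+f),\qquad\norm{g_2}_{C^5}\le C(\kappa_*z+f).
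\]
We will also use the identity
\begin{equation}\label{logdiff}
\nabla(\ln U-\ln U_\kappa)=\frac{\nabla\tU}U-\frac{\tU\,\nabla U_\kappa}{UU_\kappa},
\end{equation}
in which $U\ge1$ is bounded in $C^8$.

On $\partial B_1$ we have $\bb\cdot y\ge\frac25$, so the backward characteristics of $\bb$ stay in $B_1$. Differentiating \eqref{diff} once and three times, respectively, and using \eqref{znorm}, we obtain
\begin{align*}
\norm{\nabla\tW}_\infty'&\le(\omega-\gamma)\norm{\nabla\tW}_\infty+C\kappa_*\norm\tU_{H^6}+C(\kappa_*z+f),\\
\norm{\nabla^3\tU}_\infty'&\le(1-3\gamma)\norm{\nabla^3\tU}_\infty+C(z+f).
\end{align*}
For $|\alpha|=5$, \eqref{diff} and \eqref{logdiff} give
\begin{align*}
(\partial_\tau+\bb\cdot\nabla)\nabla\tU^\alpha&=(1-6\gamma)\nabla\tU^\alpha-\nabla\tW^\alpha+\nabla g_1^\alpha,\\
(\partial_\tau+\bb\cdot\nabla)\tW^\alpha&=(\omega-5\gamma)\tW^\alpha-\tfrac\kappa4\dv(U^{-1}\nabla\tU^\alpha)+g_2^\alpha+\kappa\varrho_\alpha,
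\end{align*}
with $\norm{\varrho_\alpha}\le C\norm\tU_{H^6}$. We test these equations with $\frac\kappa{4U}\nabla\tU^\alpha$ and $\tW^\alpha$.

Let $\mathfrak e$ be the integrand in $e^2$. The two coupling terms add up to a boundary integral, which is at most $\frac14\sqrt\kappa\int_{\partial B_1}\mathfrak e$. The transport terms produce the boundary integral $-\frac12\int_{\partial B_1}(\bb\cdot y)\mathfrak e$, which absorbs it. In the interior we have $\dv\bb=2\gamma$ and
\[
(\partial_\tau+\bb\cdot\nabla)\ln\frac\kappa U=\frac{\kappa'}\kappa-1+\frac{W-f_1}U\le\frac14 .
\]
The resulting coefficients are $\omega-4\gamma$ for $\tW^\alpha$ and at most $\frac98-5\gamma$ for $\nabla\tU^\alpha$. Both are less than $-1$. Hence
\[
e'\le-e+C\kappa_*\norm\tU_{H^6}+C(\kappa_*^{1/2}z+f).
\]
We add the three inequalities with the weights that appear in $z$, and use \eqref{znorm}. This gives $z'\le-\frac13z+C\kappa_*^{1/2}z+C\kappa_*q+Cf$, and so
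\begin{equation}\label{zeq}
z'\le-\tfrac14z+C\kappa_*q+Cf .
\end{equation}

\emph{Step 2: the slow modes.} Let $\bD:=\bN-\kappa(\bM+\bM^2)$. Equation \eqref{mod3} reads
\[
\bN'=-\bD+(1+\omega-2\gamma)\bN-\tfrac\kappa8\nabla^2\Delta U(0)+O(\kappa_*z+f).
\]
For the stationary profile the same equation says that $3\kappa\cdot2\kappa\bI=\frac\kappa8\nabla^2\Delta U_\kappa(0)$. We subtract this identity. By \eqref{znorm} we have $|\nabla^4\tU(0)|\le C\kappa_*^{-1/2}z$, and with \eqref{modz} and \eqref{modz2} we get
\[
\bN'=-\bD+O(\kappa_*^{1/2}z+f).
\]
By \eqref{mod2} and \eqref{modz},
\begin{equation}\label{Meq}
\bQ'=\bM'=\tfrac12(\tr\bN)\bM-\bN+O(\kappa_*^{1/2}z+f).
\end{equation}
In particular, $|\bM'|\le C(\kappa_*q+z+f)$. Together with \eqref{modz2} this yields
\begin{equation}\label{Deq}
|\bD|'\le-|\bD|+C(\kappa_*^{1/2}z+\kappa_*^2q+f).
\end{equation}
Since $\bQ^2=q^2\bI$, we have $\bN=\kappa\big((2+q^2)\bI+3\bQ\big)+\bD$. We insert this into \eqref{Meq} and into the formula for $\kappa'$ in \eqref{mod1}. With $r:=|\bD|+\kappa_*^{1/2}z+f$, the result is $\bQ'=-\kappa(1-q^2)\bQ+O(r)$ and $\kappa'/\kappa=-\kappa q^2+O(r)$. As $q$ is a Euclidean norm of $\bQ$, it follows that
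\begin{equation}\label{slow}
q'=-\kappa(1-q^2)q+O(r),\qquad\big(\ln(\kappa\sqrt{1-q^2})\big)'=O(r).
\end{equation}
In the second formula the two terms $\pm\kappa q^2$ have cancelled.

\emph{Step 3: conclusion.} Let $Y:=q+C_1|\bD|+\kappa_*^{1/4}z$, where $C_1$ is twice the constant in the first formula of \eqref{slow}. We combine \eqref{zeq}, \eqref{Deq} and \eqref{slow}, and use $q\le q_1$. This gives
\begin{align*}
Y'&\le-\big(\kappa(1-q_1^2)-C\kappa_*^{5/4}\big)q-\tfrac12C_1|\bD|-\big(\tfrac14\kappa_*^{1/4}-C\kappa_*^{1/2}\big)z+Cf\\
&\le-C^{-1}\kappa_*Y+Cf .
\end{align*}
At $\tau=0$ we have $|\bD|+z\le C\kappa_*$. By the bounds for $f$ in Proposition \ref{prop1},
\[
q\le Y\le q_*+C\eps_*+o(1),\qquad\kappa_*\int Y\,d\tau\le C,\qquad Y\le C_*e^{-\kappa_*\tau/C}.
\]
The last bound, together with \eqref{znorm}--\eqref{modz2}, gives \eqref{decay}.

Integrating \eqref{zeq}, we find $\int z\,d\tau\le C$. Integrating \eqref{Deq}, we then find $\int r\,d\tau\le C\eps_*^{1/2}+o(1)$. The bound for $\kappa\sqrt{1-q^2}$ now follows from \eqref{slow} and \eqref{init}. \qed

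\section{Proof of Theorem \ref{main}}\label{sec:proof}

Let $[0,T)$ be the maximal interval from Proposition \ref{local}. By \eqref{init} and \eqref{initlow}, conditions \ref{B1}--\ref{B4} hold strictly at $t=0$. Suppose that they hold on $[0,t_1)$ for some $t_1<T$. Then $a$ is bounded below, so $\tau$ is bounded. Since $\omega$, $\gamma$ and $\zeta$ are bounded, $A$ and $L$ stay in compact subsets of $(0,\infty)$, and $\xi$ has a limit. Hence the conditions hold at $t_1$.

By Propositions \ref{prop1} and \ref{prop2} they hold there strictly, because $A$ and $L$ decrease. The minimum at $\xi(t_1)$ is nondegenerate, so the implicit function theorem continues $\xi$ beyond $t_1$. Consequently \ref{B1}--\ref{B4}, and both propositions, hold on all of $[0,T)$.

It follows that $T=\int\eps L^2\,d\tau\le CL(0)^2<\infty$. If $\tau$ stayed bounded, then $u\ge a$ and $L$ would be bounded below, and \eqref{crude} would bound $\Lambda$. This contradicts Proposition \ref{local}. So $\tau\to\infty$ as $t\to T$. Since $U\ge1$, the point $\xi(t)$ is a global minimum of $u(t)$, that is, a maximum of $c(t)$.

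By \eqref{decay}, $q\to0$ and $\kappa$ converges exponentially to some $\kappa_\infty$, which lies in $[\kappa_*/2,2\kappa_*]$ by \ref{B1}. Moreover, $\omega-\kappa_\infty$ and $\gamma-\frac12+\kappa_\infty$ are integrable in $\tau$. Hence the quantities
\[
e^\tau a,\qquad e^{\kappa_\infty\tau}A,\qquad e^{(1/2-\kappa_\infty)\tau}L,\qquad e^{(1-\kappa_\infty)\tau}\sigma
\]
have positive limits. The same is then true of $e^{(1-\kappa_\infty)\tau}(T-t)$, because $T-t=\int_\tau^\infty\sigma$. This gives the rates for $a$ and $L$ in \eqref{asym}. By \eqref{decay}, $U\to U_{\kappa_\infty}$ in $C^4(B_1)$ and $W\to W_{\kappa_\infty}$ in $C^3(B_1)$. Since $1-c=\beta^{-1}V(1)(1-e^{-aU})$, we obtain \eqref{asym}.

The function $W_{\kappa_\infty}$ is not constant on $B_1$, since $\nabla^2W_{\kappa_\infty}(0)=4\kappa_\infty\bI$. So $\norm{\nabla h}_\infty$ is bounded below by a multiple of $A/L$, which tends to infinity because $\kappa_\infty<\frac14$.

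Finally, consider \eqref{pressure} on the disc $|x-\xi|\le L$. There $\nabla\pi$, $\nabla u$ and $\nabla^2u$ are bounded, and $L|\nabla^3u|\le CaL^{-2}\to0$. Therefore $L\nabla p\to\theta\beta^{-1}\nabla\ln U_{\kappa_\infty}$ uniformly for $y\in B_1$. Hence $\norm{\nabla p}_\infty\to\infty$. \qed

\begin{proof}[Proof of Corollary \ref{dense}]
We take the union of the sets \eqref{data} over all contact states satisfying \eqref{small}. It is open, and its closure contains each such state, since $(c_*-s,\bv_*)$ belongs to it for small $s>0$.

Smooth pairs $(c,\bv)$ with $|c|<1$ are dense in the energy space, so it suffices to approximate such a pair by contact states. In two dimensions there are smooth cut-off functions $0\le\chi_j\le1$, equal to $1$ near $0$, whose supports shrink to $0$ and which satisfy $\norm{\chi_j}_{H^1}\to0$. For large $j$, the pairs
\[
c_j=(1-\chi_j)c+\chi_j(1-|x|^2),\qquad\bv_j=(1-\chi_j)\bv+\lambda\chi_jx
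\]
are contact states with $\nabla^2c_j(0)=-2\bI$ and $\dv\bv_j(0)=2\lambda$. They satisfy \eqref{small} for a large $\lambda$ independent of $j$, and they converge to $(c,\bv)$ in $H^1\times L^2$.
\end{proof}

\appendix

\section{On the maximal regularity of the linearized problem}

\begin{lemma}\label{maxreg}
Let $n\ge3$, $T_0\le1$ and $u_0\in H^{n+1}$ with $0\le u_0\le u_+$. For every $(g,\mathbf g)\in\mathbb Y^n$ and every initial value in $H^{n+1}\times H^n$, the equation $\mathcal L(w,\bw)=(g,\mathbf g)$, with $\mathcal L$ as in \eqref{lin}, has a unique solution in $\mathbb X^n$. The norm of the solution operator is bounded in terms of $\norm{u_0}_{H^{n+1}}$, uniformly in $T_0$.
\end{lemma}

\begin{proof}
Constants may depend on $\norm{u_0}_{H^{n+1}}$. Let $(w,\bw)\in\mathbb X^0$ be a solution, and put $N=\norm g+\norm{\mathbf g}_{H^{-1}}$. We test the first equation with $w-\dv(\rho_0K_0\nabla w)$ and the second with $\rho_0\bw$. The coupling terms cancel to highest order, and \eqref{korn} gives
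\[
\frac12\frac d{dt}\int\big(w^2+\rho_0K_0|\nabla w|^2+\rho_0|\bw|^2\big)+\nu_*\norm{\nabla\bw}^2\le C(\norm w_{H^1}+\norm\bw+N)(\norm w_{H^2}+\norm\bw_{H^1}).
\]
Testing the second equation with $\nabla w$, and using the first one to replace $\partial_tw$, we get
\[
\frac d{dt}\int\bw\cdot\nabla w+\frac12\int K_0|\Delta w|^2\le C(\norm\bw_{H^1}^2+\norm w_{H^1}^2+N^2).
\]
We add a small multiple of the second inequality to the first and apply the inequalities of Young and Gronwall. The time derivatives are then read off from the equations. This proves the a priori estimate in $\mathbb X^0$.

For $|\alpha|=j\le n$ we have $\norm{\partial^\alpha(\psi\varphi)-\psi\varphi^\alpha}\le C\norm\psi_{H^{n+1}}\norm\varphi_{H^{j-1}}$. So the commutator of $\partial^\alpha$ and $\mathcal L$ maps $\mathbb X^{j-1}$ boundedly into $\mathbb Y^0$, and the estimate in $\mathbb X^n$ follows by induction.

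If $u_0=0$, the coefficients are constant, and the problem is solved by Fourier series together with this estimate. The method of continuity along $su_0$, $s\in[0,1]$, gives the general case.
\end{proof}

\section{Computations for the profiles}\label{app:prof}

We prove Lemma \ref{prof}. Write $U=U_\kappa$, $W=W_\kappa$, $s=|y|^2$, $P=U^{1-\kappa}$ and $Z=(1-2\kappa)P+\kappa$. By \eqref{profile},
\[
(1-\kappa)s=U^{-\kappa}(P-1),\qquad(1-\kappa)\frac{ds}{d\ln U}=U^{-\kappa}Z>0 .
\]
Hence $U$ is well defined and smooth in $(\kappa,s)$, and
\[
\partial_s\ln U=\frac{(1-\kappa)U^\kappa}Z,\qquad s\,\partial_s\ln U=\frac{P-1}Z .
\]
We have $y\cdot\nabla=2s\partial_s$ and $(1-2\kappa)(P-1)=Z-(1-\kappa)$. It follows that
\[
W=\frac{(1-\kappa)U}Z,\qquad\frac14\Delta\ln U=\partial_s\frac{P-1}Z=\frac{(1-\kappa)^3U}{Z^3}=\frac{(1-\kappa)^2}{Z^2}W .
\]
Moreover,
\[
\frac{d\ln W}{d\ln U}=1-\frac{(1-2\kappa)(1-\kappa)P}Z=\frac{\kappa(Z+1-\kappa)}Z,
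\]
and therefore
\[
(\tfrac12-\kappa)\,y\cdot\nabla W=\kappa W\,\frac{Z^2-(1-\kappa)^2}{Z^2}=\kappa W-\frac\kappa4\Delta\ln U .
\]
This is the second stationary equation in \eqref{pull}. The first one is the definition of $W$. Finally, $U=1+s+O(s^2)$ and $W=1+2\kappa s+O(s^2)$, which gives $\bM=\bI$ and $\bN=2\kappa\bI$. \qed

\end{document}
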